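\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{df}[thm]{\bf Definition}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{ex}[thm]{\bf Example}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ov}{\overline}
\newcommand{\g}{\mf g}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\D}{\mathbb D}
\newcommand{\cO}{\mc O}
\newcommand{\cP}{\mathscr P}
\newcommand{\be}{{\bf e}}
\newcommand{\one}{{\bf 1}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\ot}{\otimes}
\newcommand{\ch}{{\rm ch}}

\begin{document}
\title[Truncated Weyl modules and ribbon tableaux]
{Truncated Weyl modules and ribbon tableaux of types $A$ and $C$}
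\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{current algebra, Weyl module, fusion product, ribbon tableau, Grothendieck resolution}
\subjclass[2020]{17B10, 17B65, 05E10, 14F08}

\begin{abstract}
A truncated Weyl module is the universal finite-dimensional highest weight module over a truncated current algebra $\g[t]/t^k\g[t]$. It has been conjectured to be a fusion product of $k$ irreducible modules. We prove this conjecture in types $A$ and $C$, for every highest weight and every $k$, and we show that it fails in each of the other types. We also express the graded character as a sum over $k$-ribbon tableaux. This extends the energy grading on tensor powers of Kirillov-Reshetikhin crystals of type $A$ from rectangles to arbitrary shapes, and it proves the monotonicity conjecture of Lascoux, Leclerc and Thibon.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

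\section{Introduction}

The energy function on a tensor product of Kirillov-Reshetikhin (KR) crystals turns tensor product multiplicities into polynomials in $q$. In type $A$ these are the generalized Kostka polynomials \cite{Sh}, and Kwon and Okado \cite{KO} showed that the same combinatorial rule governs the KR crystals of the generalized quantum group attached to $\mf{gl}_{M|N}$. This construction is tied to rectangular shapes. Two other constructions make sense for all shapes. One is the fusion product of Feigin and Loktev \cite{FL}, a graded module over the current algebra $\g[t]$, which recovers the energy grading for KR modules \cite{DK,Na2}. The other is the spin generating function of ribbon tableaux of Lascoux, Leclerc and Thibon \cite{LLT}. Feigin and Loktev conjectured that the fusion product is associative and independent of its parameters, and they expected its graded character to be of ribbon type. However, it is defined by a filtration, and it has been computed in few cases beyond KR and Demazure modules (cf.~\cite{FFL,KM}).

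Every fusion product of $k$ irreducible modules whose highest weights add up to $\la$ is a quotient of one module given by generators and relations, the {\em truncated Weyl module} $W_k(\la)$. A conjecture that grew out of the work of Chari, Fourier and Sagaki \cite{CFS} (see \cite{Fo,KL,FMM,FFL}) asserts that $W_k(\la)$ is itself such a fusion product, with $\la$ divided as evenly as possible, whenever $k$ is at most the sum of the coefficients of $\la$ on the fundamental weights. It has been proved for $\mf{sl}_2$ \cite{CV}, for special weights where $W_k(\la)$ is a Demazure module or close to one \cite{KL,FMM}, and for $k=2$ in some cases of rank two \cite{BK}. For large $k$ one recovers the local Weyl module, which is understood \cite{CL,Na1}.

In this paper we determine the simple Lie algebras for which the conjecture holds. Let $\g$ be $\mf{sl}_{n+1}$ or $\mf{sp}_{2n}$. Regard $\la$ as a partition, and let $\la^{(j)}$ consist of its columns $j,j+k,j+2k,\ldots$. Our main result (Theorem \ref{thm:main}) is that, for all $\la$ and $k$,
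\[
W_k(\la)\cong V(\la^{(1)})*\cdots*V(\la^{(k)}),\qquad
\ch_q W_k(\la)=\sum_T q^{{\rm cospin}(T)}x^T .
\]
The fusion product may be taken with any parameters and any bracketing. The sum runs over the semistandard $k$-ribbon tableaux whose shape is $\la$ with each row repeated $k$ times, subject in type $C$ to a ribbon version of King's condition. In every other type the conjecture is false (Proposition \ref{prop:other}).

The case $\la=k\mu$ proves the predictions of Feigin and Loktev for all fusion powers $V(\mu)^{*k}$ in types $A$ and $C$. In type $A$ it carries over to $\mf{gl}_{M|N}$ (Corollary \ref{cor:super}). We make no claim about fusion products of arbitrary tuples. The surjection $W_{k+1}(\la)\to W_k(\la)$ shows that the difference $H^{(k+1)}_\mu-H^{(k)}_\mu$ of two consecutive $H$-functions is Schur positive (Theorem \ref{thm:LLT}). This was conjectured in \cite[Section 6]{LLT}. Its specialization at $q=1$ was proved by Lam, Postnikov and Pylyavskyy \cite{LPP}, and we know of no earlier proof of the full statement.

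The difficulty is to bound $\dim W_k(\la)$ from above, and our argument has three steps. We first embed the dual module, after a degeneration in type $C$, in the sections of a bundle on a jet scheme of flag varieties of $GL_n$. This scheme deforms to a product of flag varieties, but it is not proper, so sections might fail to deform. We next construct complexes on the Grothendieck resolution of $\mf{gl}_{nk}$ by means of the braid group action of Riche and Bezrukavnikov \cite{Ri,BR}. They obey the straightening rules of the $q$-wedges of Kashiwara, Miwa and Stern \cite{KMS}, which yields both a vanishing theorem and the ribbon formula. Finally, we apply the vanishing theorem to a complex and to its dual. This produces a Cohen-Macaulay sheaf on a partial compactification of the jet scheme with boundary of codimension at least two, and it follows that all sections deform.

Several of these ideas have precedents. The relation between $q$-wedges and ribbons is due to \cite{LLT,LT}; see also \cite{GH}. Our orthogonality argument is modelled on the theory of exotic sheaves \cite{Be,MR}. The deduction of the Cohen-Macaulay property from two vanishing statements follows \cite{BR}.

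Section 2 introduces the modules and the tableaux, and reduces the problem to a space of semi-invariants. Section 3 collects the properties of the braid functors. The complexes are constructed in Section 4, and the semi-invariants are computed in Section 5. Section 6 contains the main theorem and its consequences.

We work over $\C$. We write $\cP_n$ for the set of partitions with at most $n$ parts, $\la'$ for the conjugate of $\la$, $\be_p$ for the $p$-th unit vector, $\be_I=\sum_{p\in I}\be_p$, and $\one=(1,\ldots,1)$.

\section{Truncated Weyl modules and ribbon tableaux}

\subsection{Truncated Weyl modules}
Let $\g=\mf n_-\oplus\mf h\oplus\mf n_+$ be a simple Lie algebra with Chevalley generators $e_i,f_i,h_i$. Let $V(\la)$ be its irreducible module of dominant highest weight $\la$. Fix $k\ge1$.

\begin{df}{\rm
The {\em truncated Weyl module} $W_k(\la)$ is the $\g[t]$-module generated by a vector $w$ with the relations
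\[
\mf n_+[t]w=0,\quad (h\ot t^s)w=\delta_{s0}\la(h)w\ \ (h\in\mf h),\quad f_i^{\la(h_i)+1}w=0,\quad t^k\g[t]w=0.
\]}
\end{df}

It is a quotient of the local Weyl module, hence finite-dimensional \cite{CP}. It is graded by the degree in $t$, and $\ch_q$ denotes the graded character. Note that $W_1(\la)=V(\la)$.

Let $M_1,\ldots,M_p$ be finite-dimensional graded cyclic $\g[t]$-modules and let $z_1,\ldots,z_p\in\C$ be distinct. Pull $M_a$ back by $t\mapsto t+z_a$. The tensor product of these pullbacks is generated by the product of the generators \cite[Section 1.1]{FL}, so it is filtered by the degree in $U(\g[t])$. The associated graded module is the {\em fusion product} $M_1*\cdots*M_p$. Irreducible modules are always taken with their highest weight vectors.

\begin{lem}\label{lem:lower}
If $\nu^1+\cdots+\nu^k=\la$, then every iterated fusion product of $V(\nu^1),\ldots,V(\nu^k)$ is a graded quotient of $W_k(\la)$.
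\end{lem}
\pf Suppose that $M_a$ is a graded quotient of $W_{k_a}(\mu^a)$. In the tensor product of the pullbacks, the generator is killed by $\mf n_+[t]$ and by $\prod_a(t-z_a)^{k_a}\g[t]$, and it is an eigenvector of $\mf h[t]$. Hence the fusion product is a quotient of $W_{\sum k_a}(\sum\mu^a)$. The lemma follows by induction.\qed

\vskip 2mm
Until Section \ref{subsec:other} we assume that $\g$ is $\mf{sl}_{n+1}$ or $\mf{sp}_{2n}$, and we identify the dominant weights with $\cP_n$. For a weakly decreasing $\la\in\Z^n$ put
\begin{equation}\label{eq:balanced}
\la^{(j)}_i=\left\lceil (\la_i-j+1)/k\right\rceil\qquad(1\le j\le k).
\end{equation}
Then $\la=\la^{(1)}+\cdots+\la^{(k)}$. We write $\la^{[k]}$ for the vector obtained by repeating each entry of $\la$ exactly $k$ times. We also put
\[
r=nk,\qquad \delta=(r-1,\ldots,1,0).
\]

\subsection{Ribbon tableaux}
On the free $\Z[v^{\pm1}]$-module spanned by all partitions, let $\mathsf H_a$ (resp.\ $\mathsf E_a$) be the operator that adds a horizontal (resp.\ vertical) strip of $a$ ribbons of size $k$ in all possible ways. Each added ribbon with $h$ rows contributes a factor $v^{h-1}$. For a sequence $b$ with distinct entries, let ${\rm inv}(b)$ be the number of pairs $p<p'$ with $b_p<b_{p'}$. We use the following standard facts \cite{LLT,LT,La}.

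\begin{lem}\label{lem:ribbon}
\begin{itemize}
\item[(1)] The ring of symmetric functions acts in such a way that the complete and elementary symmetric functions of degree $a$ act by $\mathsf H_a$ and $\mathsf E_a$.
\item[(2)] Let $l\le r$ and $\kappa\in\cP_l$. Modulo partitions with more than $l$ parts,
\[
\mathsf E_a\kappa=\sum_I v^{{\rm inv}(\kappa+\delta+k\be_I)}\kappa_I .
\]
Here $I$ runs over the $a$-subsets of $\{1,\ldots,l\}$ such that $\kappa+\delta+k\be_I$ has distinct entries, and $\kappa_I+\delta$ is its decreasing rearrangement.
\end{itemize}
\end{lem}

We introduce an alphabet $\I$ and a function $m:\I\to\{1,\ldots,n\}$ by
\[
\begin{array}{lll}
\text{type }A_n:&\I=\{1<2<\cdots<n+1\},&m(a)=n,\\
\text{type }C_n:&\I=\{1<\ov1<\cdots<n<\ov n\},&m(i)=m(\ov i)=i.
\end{array}
\]
Characters of $\g$ are written in the variables $x_a$ $(a\in\I)$, with $x_1\cdots x_{n+1}=1$ in type $A$ and $x_{\ov i}=x_i^{-1}$ in type $C$. For $\la\in\cP_n$ put
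\begin{equation}\label{eq:G}
\mc G_k(\la)=\sum_Tq^{{\rm cospin}(T)}x^T .
\end{equation}
The sum is over the semistandard $k$-ribbon tableaux $T$ of shape $\la^{[k]}$ with letters in $\I$, in which the ribbons labelled $a$ lie in the first $k\,m(a)$ rows. A ribbon with $h$ rows contributes $(k-h)/2$ to the cospin, and a ribbon labelled $a$ contributes $x_a$ to $x^T$.

For $k=1$ these are the semistandard tableaux in type $A$ and King's tableaux \cite{Ki} in type $C$. Thus
\begin{equation}\label{eq:king}
\mc G_1(\la)=\ch\, V(\la).
\end{equation}
Stretching each box of such a tableau to a vertical ribbon shows that $\mc G_k(\la)$ has a non-zero term of degree $0$ in $q$.

\begin{ex}{\rm
Let $k=2$ and $\la=(2)$, so that $\la^{[2]}=(2,2)$. A tableau consists of two vertical dominoes with labels $a\le a'$, or of two horizontal dominoes with labels $a<a'$. Hence $\mc G_2(\la)=\ch\,S^2V+q\,\ch\,\Lambda^2V$, where $V$ is the natural representation. This is the graded character of $V*V$.}
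\end{ex}

\subsection{Semi-invariants on jet schemes}
Put $R=\C[t]/(t^k)$. For a smooth variety ${\bf Z}$, its jet scheme ${\bf Z}(R)$ is smooth, and ${\bf Z}(R)\to{\bf Z}$ is a locally trivial fibration in affine spaces. Let $Fl$ be the variety of complete flags $F_1\subset\cdots\subset F_n=\C^n$, and consider the vector bundle over $Fl$
\[
{\bf F}=\{\,(F_\bullet,(\phi_a)_{a\in\I})\mid \phi_a\in F_{m(a)}\,\}.
\]
For $\la\in\cP_n$, let $A_k(\la)$ be the space of regular functions $f$ on ${\bf F}(R)$ such that
\begin{equation}\label{eq:semi}
f(\beta y)=\prod_i\beta_{ii}(0)^{\la_i}f(y)\qquad\text{for all lower triangular }\beta\in GL_n(R).
\end{equation}
We define $\ch_qA_k(\la)$ by letting $x_a$ record the degree in $\phi_a$ and $q$ the weight under rescaling of $t$. The coefficient of $t^s$ in $\phi_a$ has $q$-degree $s$.

\begin{prop}\label{prop:upper}
We have $\ch_qW_k(\la)\le\ch_qA_k(\la)$ coefficientwise.
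\end{prop}
\pf Let $\mathsf G$ be $SL_{n+1}$ or $Sp_{2n}$, acting on a space with basis $(\varepsilon_a)_{a\in\I}$. We take as Borel subgroup the stabilizer of the subspaces $\langle\varepsilon_1,\ldots,\varepsilon_i\rangle$, $i\le n$. The module $W_k(\la)$ integrates to $\mathsf G(R)$, and the matrix coefficients $g\mapsto\langle\zeta,gw\rangle$ embed $W_k(\la)^*$ in $\C[\mathsf G(R)]$.

The subgroup fixing $\varepsilon_1,\ldots,\varepsilon_n$ is unipotent and lies in the Borel subgroup. So these functions depend only on the corresponding $n$ columns of $g$. Let $\phi_a\in R^n$ be the $a$-th row of these columns. We obtain functions on ${\bf I}(R)$ that satisfy \eqref{eq:semi}. Here ${\bf I}$ is the variety of tuples $(\phi_a)$ spanning $\C^n$, subject in type $C$ to $\sum_i\phi_i\wedge\phi_{\ov i}=0$.

{\em Case 1}. In type $A$, the complement of ${\bf I}$ in $(\C^n)^{n+1}$ has codimension $2$. Hence the functions extend to $(R^n)^{n+1}$, and we pull them back to ${\bf F}(R)$.

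{\em Case 2}. In type $C$, consider for $\eta\neq0$ the equation $\sum_i\eta^i\phi_i\wedge\phi_{\ov i}=0$. Let $\Omega$ be the open set of tuples for which one can choose $u_i\in\{\phi_i,\phi_{\ov i}\}$ so that $u_1,\ldots,u_n$ is a basis. Let $\mc I\subset\C\times\Omega$ be the closure of the set of solutions $(\eta,\phi)$.

On the chart given by one choice of the $u_i$, put $u'_i=\phi_{\ov i}$ if $u_i=\phi_i$, and $u_i'=-\phi_i$ otherwise. Write $u'_i=\sum_ja_{ij}u_j$. Then $\mc I$ is defined by
\[
a_{ij}=\eta^{j-i}a_{ji}\qquad(i<j).
\]
Thus $\mc I$ is smooth over the $\eta$-line. Its fibre at $\eta=0$ consists of the tuples for which $\phi_1,\phi_{\ov1},\ldots,\phi_i,\phi_{\ov i}$ span a space of dimension $i$ for every $i$. This is the open subset ${\bf F}^\circ\subset{\bf F}$ where, for each $i$, the vectors $\phi_i,\phi_{\ov i}$ do not both lie in $F_{i-1}$. Its complement has codimension $2$.

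The relative jet scheme of $\mc I$ is smooth over the $\eta$-line, with irreducible special fibre ${\bf F}^\circ(R)$. For $0\neq f\in W_k(\la)^*$, the function $f(\phi_i,\eta^i\phi_{\ov i})$ is regular on its part $\eta\neq0$. Write it as $\eta^{o(f)}\widetilde f$, where $\widetilde f$ is regular everywhere and non-zero on ${\bf F}^\circ(R)$. The restriction of $\widetilde f$ extends to ${\bf F}(R)$ and satisfies \eqref{eq:semi}. It has weight $o(f)$ under the action $\phi_{\ov i}\mapsto\tau^i\phi_{\ov i}$ of $\tau\in\C^\times$. Hence the associated graded space of $W_k(\la)^*$ for the filtration by $o(f)$ embeds in $A_k(\la)$. The construction respects the $\mf h$-weights and the $q$-degree.\qed

\section{Flops of the Grothendieck resolution}

\subsection{Braid functors}
Let $U=\C^r$ and $G=GL(U)$. Let $Y$ be the variety of pairs $(X,U^\bullet)$, where $X\in{\rm End}(U)$ preserves the complete flag $U=U^0\supset\cdots\supset U^r=0$. It is smooth of dimension $r^2$, with trivial canonical bundle. Let $\xi_i$ be the eigenvalue of $X$ on the line bundle $\ell_i=U^{i-1}/U^i$. Put $\cO(\gamma)=\bigotimes_i\ell_i^{\gamma_i}$ for $\gamma\in\Z^r$. This bundle is globally generated when $\gamma$ is weakly decreasing.

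We let $\C^\times$ act so that the entries of $X$ have degree $2$, and we work in bounded derived categories of $G\times\C^\times$-equivariant coherent sheaves. All functors are derived. The shift $\langle1\rangle$ raises the grading by one and multiplies Hilbert series by $v$. The symbol $\simeq$ denotes an isomorphism up to such a grading shift, never up to a cohomological shift. We put
\[
\D=R\mc Hom(-,\cO),\qquad h(F)=R\Gamma(F)^G .
\]

For $1\le i<r$, let $\pi_i:Y\to Y_i$ be the map that forgets $U^i$. The bundle $\mc U_i=U^{i-1}/U^{i+1}$ is pulled back from $Y_i$. Let $Z_i\subset Y\times_{Y_i}Y$ be defined by $p_2^*\xi_i=p_1^*\xi_{i+1}$, where $p_1,p_2$ are the projections. It is symmetric in the two factors. Each projection is the blow-up of the smooth locus of codimension $2$ where $X$ is scalar on $\mc U_i$. Put
\[
T_i=p_{1*}p_2^*\langle-1\rangle .
\]
By \cite{Ri,BR}, {\em the $T_i$ are equivalences and their kernels satisfy the braid relations}.

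\begin{lem}\label{lem:braid}
The following hold on $Y$, and on either factor of $Y\times Y$.
\begin{itemize}
\item[(1)] $T_i$ commutes with tensoring by bundles pulled back from $Y_i$. Moreover $T_i\cO\cong\cO\langle-1\rangle$ and $\pi_{i*}T_i\cong\pi_{i*}\langle-1\rangle$.
\item[(2)] $T_i(\ell_{i+1}\ot T_iF)\cong\ell_i\ot F$. In particular $T_i\ell_{i+1}\simeq\ell_i$.
\item[(3)] $\D T_i\cong T_i^{-1}\D$, and the kernels of $T_i$ and $T_i^{-1}$ are symmetric.
\item[(4)] $\pi_{i*}F=0$ if and only if $T_iF\cong F\langle1\rangle[1]$.
\end{itemize}
\end{lem}
\pf (1) follows from the projection formula and $p_{1*}\cO=p_{2*}\cO=\cO$.

The exceptional divisor $\mc E$ is the relative canonical divisor of both projections. The inverse of $p_{1*}p_2^*$ is its right adjoint, which by symmetry is $p_{1*}(p_2^*(-)\ot\cO(\mc E))$. Together with Grothendieck duality, this gives (3). The endomorphism $X-p_1^*\xi_{i+1}$ of $\mc U_i$ induces a map $p_1^*\ell_i\langle2\rangle\to p_2^*\ell_{i+1}$ with zero divisor $\mc E$. Hence $T_i^{-1}F\cong\ell_i^{-1}\ot T_i(\ell_{i+1}\ot F)$, which is (2).

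The fibre product $Y\times_{Y_i}Y$ is a local complete intersection of the expected dimension. It is the reduced union of $Z_i$ and the diagonal $\Delta$, and in it the ideal of $Z_i$ is isomorphic to $\cO_\Delta\langle2\rangle$. So there is a triangle $F\langle1\rangle\to\pi_i^*\pi_{i*}F\langle-1\rangle\to T_iF$. This proves one implication in (4). Conversely, if $T_iF\cong F\langle1\rangle[1]$, then $\pi_{i*}F\simeq\pi_{i*}F[1]$ by (1), and this bounded complex must vanish.\qed

\subsection{Action on line bundles}
A {\em word} is a sequence $c\in\{0,\ldots,k-1\}^r$ in which each letter occurs $n$ times. Put $\ov c=(k-1)\one-c$. We call $b\in\Z^r$ {\em admissible} if $b=k\nu+c$ for some $\nu\in\Z^r$ and some word $c$. Put $b^*=(r-1)\one-b$, and let $\|b\|$ be the Euclidean distance from $b$ to $\frac{r-1}2\one$. Thus $\|b^*\|=\|b\|$. Let $s_i$ interchange the entries $i$ and $i+1$.

If $c_i\neq c_{i+1}$, the {\em flop from $c$ to $s_ic$} is $T_i$ when $c_i<c_{i+1}$, and $T_i^{-1}$ when $c_i>c_{i+1}$.

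For $\beta\in\Z^r$, we call an object {\em $(c,\beta)$-small} if it lies in the triangulated subcategory generated by the $\cO(-\gamma)\langle j\rangle$ with $\|k\gamma+c\|<\|\beta\|$. We write $F\equiv_c\cO(-\gamma)$ if $F$ is an iterated extension of $(c,k\gamma+c)$-small objects and of a single grading shift of $\cO(-\gamma)$.

\begin{lem}\label{lem:inward}
Let $\Phi$ be the flop from $c$ to $s_ic$. Then $\Phi$ takes $(c,\beta)$-small objects to $(s_ic,\beta)$-small objects, and $\Phi\,\cO(-\gamma)\equiv_{s_ic}\cO(-s_i\gamma)$ for all $\gamma$.
\end{lem}
\pf We prove the second assertion by induction on the norm of $\beta=k\gamma+c$. The first assertion for a given norm follows from the second for smaller norms.

Suppose that $|\beta_i-\beta_{i+1}|<k$. If $c_i<c_{i+1}$, then $\gamma_i-\gamma_{i+1}\in\{0,1\}$, and $\Phi\,\cO(-\gamma)\simeq\cO(-s_i\gamma)$ by Lemma \ref{lem:braid}(1),(2). The case $c_i>c_{i+1}$ is the inverse of this one.

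In general we may assume that $\beta_i>\beta_{i+1}$, the other case being symmetric. Choose $a\ge0$ with $ak<\beta_i-\beta_{i+1}<(a+1)k$, and put $\gamma'=\gamma-a\be_i$. By the previous case,
\[
\Phi\big(\cO(-\gamma')\ot S^a\mc U_i^*\big)\simeq\cO(-s_i\gamma')\ot S^a\mc U_i^* .
\]
The bundle $\cO(-\gamma')\ot S^a\mc U_i^*$ is filtered by the $\cO(-\gamma+j(\be_i-\be_{i+1}))$ with $0\le j\le a$. The right-hand side is filtered by the line bundles with the transposed weights. For $0<j\le a$ we have $\|\beta-jk(\be_i-\be_{i+1})\|<\|\beta\|$. So all the terms with $j>0$ are small on both sides, and the induction hypothesis gives the claim.\qed

\section{The complexes $K(b,b')$}

\subsection{Construction}
We divide $\{1,\ldots,r\}$ into $k$ consecutive {\em segments} of length $n$. Let $c^0$ be the word equal to $j-1$ on the $j$-th segment, and let $\rho\in\Z^r$ be equal to $(n-1,\ldots,1,0)$ on every segment.

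Let $S\subset Y\times Y$ consist of the points $(X,U^\bullet,X',U'^\bullet)$ such that $X=X'$, $U^{jn}=U'^{jn}$ for all $j$, and $X$ acts on $U^{(j-1)n}/U^{jn}$ by the scalar $j\e$ for some $\e\in\C$. Since $\e$ is a fixed multiple of ${\rm tr}\,X$, we regard it as a function on $Y\times Y$. The variety $S$ is smooth of dimension $r^2-r+1$, so its codimension is $d=r^2+r-1$. Put
\[
K_0=\cO_S\ot\big(\cO(-\rho)\boxtimes\cO(-\rho)\big).
\]

For words $c,c'$, we define $K_{c,c'}$ by applying two sequences of flops to $K_0$. On the first factor we follow a shortest path of adjacent transpositions from $c^0$ to $c$. On the second factor we follow a shortest path from $\ov{c^0}$ to $c'$. The first path uses only the $T_i$ and the second only the $T_i^{-1}$, so by the braid relations the result does not depend on the paths. For admissible $b=k\nu+c$ and $b'=k\nu'+c'$, put
\[
K(b,b')=K_{c,c'}\ot\big(\cO(\nu)\boxtimes\cO(\nu')\big).
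\]

\begin{lem}\label{lem:straight}
The following hold for $\pi_i$ on the first factor, and similarly on the second.
\begin{itemize}
\item[(1)] If $b_i=b_{i+1}$, then $\pi_{i*}K(b,b')=0$.
\item[(2)] If $0<b_{i+1}-b_i<k$, then $\pi_{i*}K(b,b')\cong\pi_{i*}K(s_ib,b')\langle1\rangle$.
\end{itemize}
\end{lem}
\pf Let $w$ be the shortest permutation with $wc^0=c$.

(1) We have $c_i=c_{i+1}$. Hence $s_iw=ws_j$, where $j$ and $j+1$ lie in one segment, and this permutation is longer than $w$. The variety $S$ is a $\mathbb P^1$-bundle over its image under $\pi_j$, and $K_0$ has degree $-1$ on the fibres. So $\pi_{j*}K_0=0$. By Lemma \ref{lem:braid}(4) and the braid relations, $\pi_{i*}K_{c,c'}=0$. Since $\nu_i=\nu_{i+1}$, the claim follows.

(2) By construction, the flop from $c$ to $s_ic$ takes $K_{c,c'}$ to $K_{s_ic,c'}$. Either $\nu_i=\nu_{i+1}$ and $c_i<c_{i+1}$, or $\nu_{i+1}=\nu_i+1$ and $c_i>c_{i+1}$. In the first case $T_iK(b,b')\cong K(s_ib,b')$ by Lemma \ref{lem:braid}(1). In the second case $K_{c,c'}=T_iK_{s_ic,c'}$, and Lemma \ref{lem:braid}(2) gives the same isomorphism. Now apply $\pi_{i*}$.

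The proof for the second factor is the same, with the $T_i^{-1}$ in the braid relations.\qed

\begin{lem}\label{lem:dual}
Let $\sigma$ interchange the factors of $Y\times Y$. Then $\D K(b,b')[d]\simeq\sigma^*K(b'^*,b^*)$.
\end{lem}
\pf Forgetting both flags except for the $U^{jn}$ maps $S$ onto a variety with trivial canonical bundle, and the fibres are products of flag varieties. So $\omega_S$ is the restriction of $\cO((n-1)\one-2\rho)^{\boxtimes2}$, up to a grading shift. Hence $\D K_0[d]\simeq K_0\ot\cO((n-1)\one)^{\boxtimes2}$. By Lemma \ref{lem:braid}(3), $\D$ turns the flop from $c$ to $s_ic$ into the flop from $\ov c$ to $s_i\ov c$. It remains to note that $\sigma^*K_0=K_0$ and $b^*=k((n-1)\one-\nu)+\ov c$.\qed

\subsection{Pieri rule}
For $1\le m\le n$, let $U_m=U'^{\,r-km}$ be the member of rank $km$ of the second flag. In particular $U_n=U$.

\begin{lem}\label{lem:pieri}
Let $b'$ be strictly decreasing, and let $\mc V$ be a bundle obtained from $U_m,\ldots,U_n$ by tensor operations. Then $h(K(b,b')\ot\Lambda^aU_m^*\ot\mc V)$ is an iterated extension of the complexes
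\[
h(K(b,b'_I)\ot\mc V)\langle{\rm inv}(b'-k\be_I)\rangle .
\]
Here $I$ runs over the $a$-subsets of $\{r-km+1,\ldots,r\}$ such that $b'-k\be_I$ has distinct entries, and $b'_I$ is its decreasing rearrangement.
\end{lem}
\pf The complex $K(b,b')\ot\Lambda^aU_m^*$ is an iterated extension of the $K(b,b'-k\be_I)$ over all $a$-subsets $I$ of $\{r-km+1,\ldots,r\}$. In $b'-k\be_I$, two entries that are out of order differ by less than $k$, and both lie among the last $km$ entries. So we can sort this vector by repeated use of Lemma \ref{lem:straight}(2), with $\mc V$ pulled back along each $\pi_i$ that is used. If two entries coincide, the term vanishes by Lemma \ref{lem:straight}(1).\qed

\subsection{Orthogonality}
We first record a consequence of Bott's theorem. Let $Q_+$ be the monoid generated by the $\be_p-\be_{p'}$ with $p<p'$. On $Y$ we have
\begin{equation}\label{eq:bott}
h(\cO(\gamma))=0\ \text{ unless }-\gamma\in Q_+,\qquad h(\cO)=\C[\xi_1,\ldots,\xi_r].
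\end{equation}
Indeed, the direct image of $\cO(\gamma)$ on the flag variety is filtered by line bundles of weights in $\gamma+Q_+$. A line bundle of weight $\gamma'$ has $G$-invariant cohomology only if $\gamma'+\delta$ is a permutation of $\delta$, and then $-\gamma'\in Q_+$.

\begin{prop}\label{prop:orth}
Let $b,b'$ be admissible and strictly decreasing. Then $h(K(b,b'))$ has no cohomology in positive degrees. It vanishes unless $b$ is a rearrangement of $b'^*$.
\end{prop}
\pf We assume that $\|b'\|\le\|b\|$. In the other case the same argument applies with the two factors, and the words $c^0$ and $\ov{c^0}$, interchanged.

Put $\beta=b'^*=k\gamma+\ov{c'}$, where $\gamma=(n-1)\one-\nu'$. Define an endofunctor on $Y$ by
\[
\Xi F={\rm pr}_{1*}\big(K_0\ot{\rm pr}_2^*(F\ot\cO((n-1)\one))\big).
\]
The kernels of the $T_i^{\pm1}$ are symmetric, and the flop from $c'$ to $s_ic'$ is also the flop from $s_i\ov{c'}$ to $\ov{c'}$. Hence
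\begin{equation}\label{eq:three}
h(K(b,b'))\cong h\big(\cO(\nu)\ot\Phi\,\Xi\,\Psi\,\cO(-\gamma)\big),
\end{equation}
where $\Psi$ is a composite of flops from $\ov{c'}$ to $c^0$, and $\Phi$ is a composite of flops from $c^0$ to $c$.

For a word $u$, let $\mc P_u$ be the closure under extensions of the $(u,\beta)$-small objects and of the objects $\cO(-\gamma')\langle j\rangle[p]$, where $p\ge0$ and $k\gamma'+u$ is a rearrangement of $\beta$. We claim that $\Phi\,\Xi\,\Psi\,\cO(-\gamma)\in\mc P_c$.

By Lemma \ref{lem:inward}, $\Psi\,\cO(-\gamma)\equiv_{c^0}\cO(-\gamma^0)$, where $k\gamma^0+c^0$ is a rearrangement of $\beta$. Since $\beta$ is strictly increasing and flops never interchange equal letters, $\gamma^0$ is strictly increasing on each segment.

Next we compute $\Xi\,\cO(-\gamma')$ for any $\gamma'$. Let $L=GL_n^k$ be the Levi subgroup given by the segments, with Weyl group $W_L$. Put $S_1={\rm pr}_1(S)$. Suppose first that $\gamma'$ is strictly increasing on each segment. By the Borel-Weil-Bott theorem, $\Xi\,\cO(-\gamma')$ is the tensor product of $\cO_{S_1}(-\rho)$ with the bundle attached to the irreducible $L$-module of highest weight $(n-1)\one-\gamma'-\rho$.

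The subvariety $S_1\subset Y$ is the zero locus of a regular section of a vector bundle. The terms of its Koszul resolution are filtered by line bundles whose weights are sums of distinct positive roots of $L$. After adding $-\rho$, these weights lie in the convex hull of $W_L(\rho-(n-1)\one)$. So $\Xi\,\cO(-\gamma')$ has a left resolution by bundles filtered by $\cO(-\gamma'')$'s, with $\gamma''$ in the convex hull of $W_L\gamma'$. As $c^0$ is $W_L$-invariant, each such $\gamma''$ either lies in $W_L\gamma'$ or satisfies $\|k\gamma''+c^0\|<\|k\gamma'+c^0\|$.

For arbitrary $\gamma'$, Bott's theorem shows that $\Xi\,\cO(-\gamma')$ is zero or a shift of the object obtained by sorting $\gamma'$ within the segments. It follows that $\Xi$ preserves $(c^0,\beta)$-small objects and that $\Xi\,\cO(-\gamma^0)\in\mc P_{c^0}$. Finally $\Phi\,\mc P_{c^0}\subset\mc P_c$ by Lemma \ref{lem:inward}. This proves the claim.

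It remains to evaluate \eqref{eq:three} on the generators of $\mc P_c$. Suppose that $\|k\gamma'+c\|\le\|b\|$ and $h(\cO(\nu-\gamma'))\neq0$. By \eqref{eq:bott}, $\alpha=\gamma'-\nu\in Q_+$. Since $b$ is decreasing, $(b,\alpha)\ge0$, and so
\[
\|k\gamma'+c\|^2=\|b+k\alpha\|^2\ge\|b\|^2+k^2(\alpha,\alpha).
\]
Hence $\gamma'=\nu$. Thus the small objects contribute nothing to \eqref{eq:three}. The other generators contribute only if $b$ is a rearrangement of $\beta$, and then they contribute $h(\cO)\langle j\rangle[p]$ with $p\ge0$.\qed

\begin{cor}\label{cor:vanish}
Let $b,b'$ be admissible and strictly decreasing. Let $\mc V$ be a direct summand of a tensor product of copies of $U_1^*,\ldots,U_n^*$ and a power of $\det U$. Then $h(K(b,b')\ot\mc V)$ has no cohomology in positive degrees. In particular, the same is true of $R\Gamma(K(b,b'))$.
\end{cor}
\pf We absorb the power of $\det U$ in $b'$. We then remove the factors $U_m^*$ one at a time by Lemma \ref{lem:pieri}, in increasing order of $m$, and apply Proposition \ref{prop:orth}. The last assertion holds because every irreducible $G$-module occurs as some $\mc V$.\qed

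\section{Cohen-Macaulay sheaves and semi-invariants}

\subsection{A partial compactification}
We now divide $\{1,\ldots,r\}$ into $n$ consecutive {\em blocks} of length $k$. Let $\ov Y$ be the variety of pairs $(X,U^0\supset U^k\supset\cdots\supset U^{nk})$ with $X$ preserving the partial flag. It is smooth with trivial canonical bundle, and it is projective over ${\rm End}(U)$. Let $\pi:Y\times Y\to\ov Y\times\ov Y$ be the projection. Put
\[
P_\e=\prod_{j=1}^k(t-j\e),\qquad R_\e=\C[t]/(P_\e).
\]
Thus $R_0=R$ and $R_1=\C^k$.

Let $\Sigma\subset\ov Y\times\ov Y$ be the closed subscheme where $X=X'$, $P_\e(X)=0$, and $X$ has characteristic polynomial $P_\e$ on each of the $2n$ successive quotients of the two partial flags. Let $\Sigma^\circ$ be the open subscheme where all these quotients are cyclic $\C[t]$-modules.

Over any base ring, a cyclic module with characteristic polynomial $P_\e$ is free of rank one over $R_\e$. So $\Sigma^\circ$ parametrizes the structures of a free $R_\e$-module on $U$, together with two complete flags of direct summands. Therefore it is smooth over the $\e$-line, with irreducible fibres
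\begin{equation}\label{eq:fibre}
\Sigma^\circ_\e=G\times_{GL_n(R_\e)}\big(Fl(R_\e)\times Fl(R_\e)\big)
\end{equation}
of dimension $r^2-r$.

\begin{lem}\label{lem:codim}
The set $\Sigma\setminus\Sigma^\circ$ lies over $\e=0$ and has dimension at most $r^2-r-2$.
\end{lem}
\pf The first assertion is clear, since $P_\e$ has distinct roots for $\e\neq0$. Let $\e=0$, so that $U$ is an $R$-module.

We claim that at a point of $\Sigma\setminus\Sigma^\circ$ at least two quotients are not cyclic. This is clear unless one of the flags has only cyclic quotients, in which case $U$ is free. Free $R$-modules are both projective and injective. So if all quotients of the other flag but one are free, then they split off, and the remaining quotient is free as well. This proves the claim.

The fibre of $\pi$ is the product of the Springer fibres of the $2n$ quotients, and a non-cyclic quotient has a Springer fibre of positive dimension. Hence the fibres over $\Sigma\setminus\Sigma^\circ$ have dimension at least $2$. Their union lies in the Steinberg variety, which has dimension $r^2-r$ \cite[Section 3.3]{CG}.\qed

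\subsection{The Cohen-Macaulay property}
For a weakly decreasing $\la\in\Z^n$, put $b(\la)=\la^{[k]}+\delta$. This vector is strictly decreasing, and each of its blocks consists of $k$ consecutive integers. In particular it is admissible. By \eqref{eq:balanced}, its entry in the $i$-th block with residue $j-1$ is
\begin{equation}\label{eq:entry}
k(\la_i^{(j)}+n-i)+j-1 .
\end{equation}
For weakly decreasing $\la,\mu\in\Z^n$, put $\mc K_{\la,\mu}=\pi_*K(b(\la),b(\mu))$.

\begin{prop}\label{prop:CM}
$\mc K_{\la,\mu}$ is a Cohen-Macaulay sheaf of pure dimension $r^2-r+1$, supported on $\Sigma$, and $\e$ is a non-zero-divisor on it. Along $\Sigma^\circ$ it is a line bundle $\mc L$ on $\Sigma^\circ$, whose restrictions to the fibres \eqref{eq:fibre} are as follows.
\begin{itemize}
\item[(1)] For $\e=0$, up to a grading shift, it is attached to the characters $\prod_i\beta_{ii}(0)^{\la_i}$ and $\prod_i\beta_{ii}(0)^{\mu_i}$ of the group of lower triangular matrices $\beta\in GL_n(R)$.
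\item[(2)] For $\e=1$, it is attached to the weights $\la^{(j)}$ and $\mu^{(k+1-j)}$ on the $j$-th factor of $(Fl\times Fl)^k$.
\end{itemize}
\end{prop}
\pf Write $\mc K=\mc K_{\la,\mu}$, $b=b(\la)=k\nu+c$ and $b'=b(\mu)=k\nu'+c'$. The correspondence $Z_i$ preserves $X$ and interchanges $\xi_i$ and $\xi_{i+1}$. So on the support of $K_{c,c'}$ we have
\begin{equation}\label{eq:support}
X=X',\quad P_\e(X)=0,\quad \xi_p=(c_p+1)\e,\quad \xi'_p=(k-c'_p)\e .
\end{equation}
Each block of $c$ and of $c'$ contains every letter once. Hence $\mc K$ is supported on $\Sigma$, which has codimension $d$ by Lemma \ref{lem:codim}.

Put $\tau=(n,n-1,\ldots,1)^{[k]}$. The bundle $\cO(\tau)\boxtimes\cO(\tau)$ is the pullback of an ample bundle $\mc A$ on $\ov Y\times\ov Y$. For $s\ge0$, the complex
\[
R\Gamma(\mc K\ot\mc A^s)=R\Gamma\big(K(b+sk\tau,b'+sk\tau)\big)
\]
has no cohomology in positive degrees, by Corollary \ref{cor:vanish}. By Serre's theorems, $\mc K$ has no cohomology sheaves in positive degrees.

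By Grothendieck duality and Lemma \ref{lem:dual},
\[
R\Gamma(\D\mc K[d]\ot\mc A^s)\simeq R\Gamma\big(K(b'^*+sk\tau,b^*+sk\tau)\big).
\]
Each block of $b^*+sk\tau$ is an increasing run of $k$ consecutive integers. By Lemma \ref{lem:straight}(2), we may reverse all these blocks at the cost of a grading shift. For $s\gg0$ the resulting vector is strictly decreasing. The same applies to $b'^*+sk\tau$. So $\D\mc K[d]$ has no cohomology sheaves in positive degrees either.

For a sheaf $\mc H$ supported in codimension at least $d$, we have $\mc Ext^p(\mc H,\cO)=0$ for $p<d$. By biduality, it follows that neither $\mc K$ nor $\D\mc K[d]$ has cohomology in negative degrees. Thus both are sheaves, which means that $\mc K$ is Cohen-Macaulay of pure codimension $d$. The fibre of $\Sigma$ over $\e=0$ has larger codimension, so $\e$ is a non-zero-divisor on $\mc K$.

Over $\Sigma^\circ$ there is a section of $\pi$ that satisfies \eqref{eq:support}. It refines each cyclic quotient by applying successively the operators $X-\xi_p$, or $X-\xi'_p$, in the prescribed order. Let $\mc L$ be the pullback of $\cO(\nu-\rho')\boxtimes\cO(\nu'-\rho')$ under this section, where $\rho'=(n-1,\ldots,0)^{[k]}$. By \eqref{eq:entry}, and since $\sum_j\la^{(j)}=\la$, it has the restrictions (1) and (2).

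Over $\e\neq0$, every flop used in the definition of $K_{c,c'}$ takes place where $\xi_i\neq\xi_{i+1}$. There $Z_i$ is the graph of an involution that interchanges $\ell_i$ and $\ell_{i+1}$. The flops keep equal letters in their order, and the $i$-th occurrence of a letter lies in the $i$-th block. So they carry the weight $\rho$ to $\rho'$, and $\mc K\simeq\mc L$ over $\e\neq0$.

Since $\e$ is a non-zero-divisor, the ideal of $\Sigma^\circ$ kills $\mc K$ along $\Sigma^\circ$. There $\mc K$ is a maximal Cohen-Macaulay sheaf of rank one on a smooth variety, hence a line bundle. The divisor $\e=0$ in $\Sigma^\circ$ is reduced and irreducible. So the isomorphism with $\mc L$ extends across it after multiplication by a power of $\e$.\qed

\begin{cor}\label{cor:free}
Let $\mc V$ be as in Corollary \ref{cor:vanish}. Then $h(K(b(\la),b(\mu))\ot\mc V)$ is a free graded $\C[\e]$-module placed in cohomological degree $0$. Its fibres at $\e=0$ and $\e=1$ are $H^0(\Sigma^\circ_\e,\mc L\ot\mc V)^G$.
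\end{cor}
\pf The bundle $\mc V$ is pulled back from $\ov Y\times\ov Y$. By Proposition \ref{prop:CM} and Corollary \ref{cor:vanish}, the complex is the module $H^0(\mc K\ot\mc V)^G$, and $H^1(\mc K\ot\mc V)^G=0$. This module is torsion-free and its grading is bounded below, so it is free. By the vanishing of $H^1$, its fibre at $\e=a$ is $H^0(\mc K/(\e-a)\mc K\ot\mc V)^G$. For $a=1$ this is the stated space. The sheaf $\mc K/\e\mc K$ is Cohen-Macaulay of pure dimension $r^2-r$. By Lemma \ref{lem:codim}, it has depth at least $2$ along $\Sigma\setminus\Sigma^\circ$. Hence its sections are the same as its sections over $\Sigma^\circ_0$.\qed

\subsection{The character of $A_k(\la)$}

\begin{thm}\label{thm:A}
For $\la\in\cP_n$, we have
\[
\dim A_k(\la)=\prod_{j=1}^k\dim V(\la^{(j)}),
\]
and $\ch_qA_k(\la)$ is equal to $\mc G_k(\la)$ times a power of $q$.
\end{thm}
\pf Put $\mc S=\bigotimes_{a\in\I}{\rm Sym}(U^*_{m(a)})$. It is a direct sum of bundles to which Corollary \ref{cor:free} applies. Over the second factor $Fl(R_\e)$ in \eqref{eq:fibre}, it is the algebra of functions on ${\bf F}(R_\e)$. The first factor is the quotient of $GL_n(R_\e)$ by the lower triangular group. Hence, by Proposition \ref{prop:CM}, the free $\C[\e]$-module $h(K(b(\la),\delta)\ot\mc S)$ has fibre $A_k(\la)$ at $\e=0$ and fibre $\bigotimes_jA_1(\la^{(j)})$ at $\e=1$. In particular
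\begin{equation}\label{eq:product}
\dim A_k(\la)=\prod_j\dim A_1(\la^{(j)}).
\end{equation}
Multiplication by $t$ on $U$ has degree $2$, so the coefficient of $t^s$ in $\phi_a$ has degree $-2s$. Thus the gradings are related by $q=v^{-2}$, up to an overall shift.

For $\kappa\in\cP_r$ with $\kappa+\delta$ admissible, let $\kappa^\dagger$ be the decreasing rearrangement of $(\kappa+\delta)^*$. Explicitly, $\kappa^\dagger_p=\delta_p-\kappa_{r+1-p}$, and $\emptyset^\dagger=\delta$. Let $\chi(\kappa,\mc V)$ be the graded Euler characteristic of $h(K(b(\la),\kappa^\dagger)\ot\mc V)$, extended linearly in $\kappa$.

Lowering the last $km$ entries of $\kappa^\dagger$ amounts to raising the first $km$ entries of $\kappa+\delta$. Let $\kappa\in\cP_{km}$, and let $\mc V$ be built from $U_m,\ldots,U_n$. Then Lemmas \ref{lem:pieri} and \ref{lem:ribbon}(2) give
\[
\chi(\kappa,\Lambda^sU_m^*\ot\mc V)=\chi(\mathsf E_s\kappa,\mc V),
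\]
where partitions with more than $km$ parts are discarded. In the representation ring, symmetric powers are polynomials in exterior powers. So by Lemma \ref{lem:ribbon}(1), the same identity holds with $S^sU_m^*$ and $\mathsf H_s$ in place of $\Lambda^sU_m^*$ and $\mathsf E_s$.

We apply this to the letters of $\I$ in increasing order, starting from $\kappa=\emptyset$. By Proposition \ref{prop:orth}, $\chi(\kappa,\cO)=0$ unless $\kappa=\la^{[k]}$. A tableau $T$ in \eqref{eq:G} receives the weight $v^{(k-1)|\la|}q^{{\rm cospin}(T)}$. Hence, up to a power of $v$,
\[
\frac{\ch_qA_k(\la)}{1-v^2}=\chi(\la^{[k]},\cO)\,\mc G_k(\la).
\]

Now $(\la^{[k]})^\dagger=b(\mu)$, where $\mu=(-\la_n,\ldots,-\la_1)$. By \eqref{eq:balanced}, the $GL_n$-modules of highest weights $\la^{(j)}$ and $\mu^{(k+1-j)}$ are dual to each other. So Corollary \ref{cor:free}, at $\e=1$, shows that $h(K(b(\la),b(\mu)))$ is free of rank one. Thus $(1-v^2)\chi(\la^{[k]},\cO)$ is a power of $v$, which proves the second assertion.

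For $k=1$, the second assertion and \eqref{eq:king} give $\dim A_1(\la)=\dim V(\la)$. The first assertion now follows from \eqref{eq:product}.\qed

\section{Structure of truncated Weyl modules}

\subsection{Types $A$ and $C$}
We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $\g$ be $\mf{sl}_{n+1}$ or $\mf{sp}_{2n}$, let $\la\in\cP_n$, and let $k\ge1$.
\begin{itemize}
\item[(1)] For any choice of parameters and any bracketing, there is an isomorphism of graded $\g[t]$-modules
\[
W_k(\la)\cong V(\la^{(1)})*\cdots*V(\la^{(k)}).
\]
\item[(2)] $\ch_qW_k(\la)=\mc G_k(\la)$.
\end{itemize}
\end{thm}
\pf By Lemma \ref{lem:lower}, Proposition \ref{prop:upper} and Theorem \ref{thm:A},
\[
\prod_j\dim V(\la^{(j)})\le\dim W_k(\la)\le\dim A_k(\la)=\prod_j\dim V(\la^{(j)}).
\]
So the surjection in Lemma \ref{lem:lower} is an isomorphism, and $\ch_qW_k(\la)=\ch_qA_k(\la)$. This is $\mc G_k(\la)$ times a power of $q$. Both $\ch_qW_k(\la)$ and $\mc G_k(\la)$ have lowest degree $0$ in $q$, so they are equal.\qed

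\begin{cor}
For every dominant weight $\mu$ in type $A$ or $C$, the fusion power $V(\mu)^{*k}$ is independent of the parameters and of the bracketing. Its graded character is $\mc G_k(k\mu)$.\qed
\end{cor}

\subsection{The other types}\label{subsec:other}
If $\g$ is simple and not of type $A$ or $C$, then its highest root $\theta$ is a fundamental weight. The pair $\la=3\theta$, $k=2$ therefore lies in the range of the conjecture.

\begin{prop}\label{prop:other}
If $\g$ is not of type $A$ or $C$, then $W_2(3\theta)$ is not a fusion product of two irreducible modules.
\end{prop}
\pf The only candidates are isomorphic to $V(2\theta)\ot V(\theta)$ or $V(3\theta)$ as $\g$-modules, and neither has a non-zero invariant.

Let $(\ ,\ )$ be the Killing form. Make $M=\g\oplus\C$ a $\g[t]$-module by $(y\ot t)y'=(y,y')\in\C$ for $y,y'\in\g$, with $t\g[t]$ acting trivially on $\C$ and $t^2\g[t]$ acting trivially on $M$. Let $e_\theta,f_\theta$ be root vectors for $\pm\theta$. The vector $e_\theta^{\ot3}\in M^{\ot3}$ satisfies the defining relations of $W_2(3\theta)$. The submodule it generates contains the non-zero invariant
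\[
(f_\theta\ot t)^3e_\theta^{\ot3}=6(f_\theta,e_\theta)^3\,1^{\ot3}.
\]
Hence $W_2(3\theta)$ has a non-zero $\g$-invariant.\qed

\subsection{Monotonicity of the $H$-functions}
For a partition $\mu$, the function $H^{(k)}_\mu(x;q)$ of \cite{LLT} is the generating function of the semistandard $k$-ribbon tableaux of shape $(k\mu_1,k\mu_2,\ldots)$. A ribbon with $h$ rows has weight $q^{(h-1)/2}$. These functions interpolate between the Schur function $s_\mu$, at $k=1$, and the modified Hall-Littlewood function $Q'_\mu$, for large $k$. Let $\omega$ be the involution $s_\kappa\mapsto s_{\kappa'}$.

\begin{thm}\label{thm:LLT}
In type $A_n$, we have $\ch_qW_k(\la)=(\omega H^{(k)}_{\la'})(x_1,\ldots,x_{n+1};q)$. For every partition $\mu$ and every $k\ge1$, the Schur coefficients of $H^{(k+1)}_\mu-H^{(k)}_\mu$ lie in $\Z_{\ge0}[q]$.
\end{thm}
\pf In type $A$ the row condition in \eqref{eq:G} is vacuous, so $\mc G_k(\la)$ is the restriction of a symmetric function to $n+1$ variables. By Lemma \ref{lem:ribbon}(1), applying $\omega$ to this function replaces horizontal ribbon strips by vertical ones. Transposition then gives the semistandard ribbon tableaux of shape $(\la^{[k]})'=k\la'$. It changes a ribbon with $h$ rows into one with $k+1-h$ rows, so it turns the cospin into the spin. Theorem \ref{thm:main}(2) now gives the first assertion.

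For the second, take $\la=\mu'$ and $n\ge|\mu|$. Then $\omega(H^{(k+1)}_\mu-H^{(k)}_\mu)$ is the graded character of the kernel of $W_{k+1}(\la)\to W_k(\la)$.\qed

\begin{ex}{\rm
Let $\la=(3,1)$ and $n\ge4$. For $k=1,2,3$, the graded character of $W_k(\la)$ is respectively
\[
s_{31},\qquad s_{31}+q(s_{22}+s_{211}),\qquad s_{31}+qs_{22}+(q+q^2)s_{211}+q^3s_{1111}.
\]}
\end{ex}

\subsection{Fusion products for $\mf{gl}_{M|N}$}
We finally return to the setting of \cite{KO}. For an $(M|N)$-hook partition $\kappa$, let $V^{M|N}(\kappa)$ be the irreducible polynomial $\mf{gl}_{M|N}$-module \cite{BeRe}. Fusion products for $\mf{gl}_{M|N}[t]$ are defined as before.

\begin{cor}\label{cor:super}
Let $\la\in\cP_M$. The fusion product of $V^{M|N}(\la^{(1)}),\ldots,V^{M|N}(\la^{(k)})$ is independent of the parameters. The graded multiplicity of $V^{M|N}(\kappa)$ in it is the coefficient of $s_{\kappa'}$ in $H^{(k)}_{\la'}$.
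\end{cor}
\pf Put $p=|\la|$, $V=\C^{M|N}$ and $\mathbb H=\C[y_1,\ldots,y_p]\rtimes\mf S_p$. Let $I_z$ be the $\mathbb H$-module induced from the product of the Specht modules $S^{\la^{(j)}}$, where the variables of the $j$-th group act by $z_j$. It contains $S^\la$ exactly once, and we filter it by the subspaces $\mathbb H_{\le s}S^\la$.

The exact functor $\Theta(I)=V^{\ot p}\ot_{\mf S_p}I$ takes $I_z$ to the tensor product of the evaluation modules, and $S^\la$ to the $\mf{gl}_{M|N}$-submodule generated by the cyclic vector. The algebra $U(\mf{gl}_{M|N}[t])$ acts through a graded surjection onto
\[
({\rm End}(V)[t]^{\ot p})^{\mf S_p}={\rm End}_{\mathbb H}\big(\Theta(\mathbb H)\big).
\]
Write $V^{\ot p}=\bigoplus_a\iota_a\C\mf S_p$ with idempotents $\iota_a$. Then this algebra is $\bigoplus_{a,a'}\iota_a\mathbb H\iota_{a'}$, and $\Theta(I)=\bigoplus_a\iota_aI$. Some $\iota_{a'}S^\la$ is non-zero and hence generates $S^\la$. So the fusion filtration is $\Theta(\mathbb H_{\le s}S^\la)$, and the fusion product is $\Theta({\rm gr}\,I_z)$.

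For $(M,N)=(p+1,0)$, the functor $\Theta$ is a Morita equivalence. By Theorems \ref{thm:main} and \ref{thm:LLT}, the graded module ${\rm gr}\,I_z$ is therefore independent of $z$, with graded Frobenius characteristic $\omega H^{(k)}_{\la'}$. Applying $\Theta$ for general $(M,N)$ completes the proof.\qed

\end{document}
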